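\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathcal H}}
\def\eps{\varepsilon}
\def\del{\partial}
\def\delbar{\overline{\partial}}
\def\dif{\mathrm{d}}
\def\loc{\mathrm{loc}}
\def\reg{\mathrm{reg}}
\def\sm{\mathrm{sm}}
\def\sing{\mathrm{sing}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}

\title[Finiteness of the regional fundamental group]{A direct proof that klt singularities have finite regional fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Braun proved that the regional fundamental group of a klt singularity is finite, and that so is the orbifold fundamental group of the smooth locus of a weakly Fano pair. We give a short proof of both theorems. The local one is obtained directly, from a log resolution and two applications of H\"ormander's $L^2$-estimate on a covering space. The global one follows by taking a cone. The proof uses neither induction on the dimension nor the minimal model program.
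\end{abstract}

\maketitle

\section*{Introduction}

All varieties are complex. A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ and an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\QQ$-Cartier. Our pairs come with a decomposition
$$
\Delta=\Delta'+\Delta'',\qquad \Delta'=\sum\Big(1-\frac{1}{m_i}\Big)\Delta_i,\qquad \Delta''\geq 0,
$$
where the $\Delta_i$ are distinct prime divisors and the $m_i>1$ are integers. Either summand may be zero, and the two may share components. The pair is \emph{Kawamata log terminal} (\emph{klt}) if all its discrepancies are greater than $-1$. It is \emph{weakly Fano} if in addition $X$ is projective and $-(K_X+\Delta)$ is nef and big.

Let $B\subseteq X$ be connected and open in the euclidean topology. The \emph{orbifold fundamental group} $\pi_1(B_\sm,\Delta')$ is obtained from $\pi_1(B_\sm\setminus\supp\Delta')$ by imposing the relation $\gamma^{m_i}=1$ for every small loop $\gamma$ around a component of $\Delta_i\cap B$. When $B$ is cut out by a sufficiently small ball around a point $x$, this is the \emph{regional fundamental group} $\pi_1^\reg(X,\Delta',x)$. For $\Delta'=0$ it is written $\pi_1^\reg(X,x)$. We give a new proof of the two main theorems of~\cite{Braun}.

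\begin{introthm}[Braun]
\label{thm:regional}
For every point $x$ of a klt pair $(X,\Delta'+\Delta'')$, the groups $\pi_1^\reg(X,\Delta',x)$ and $\pi_1^\reg(X,x)$ are finite.
\end{introthm}

\begin{introthm}[Braun]
\label{thm:global}
For every weakly Fano pair $(Y,D'+D'')$, the group $\pi_1(Y_\sm,D')$ is finite.
\end{introthm}

In dimension at least two, the local fundamental group $\pi_1^\loc(X,x)=\pi_1(B\setminus x)$ is a quotient of $\pi_1^\reg(X,x)$, because $X$ is normal. So Theorem~\ref{thm:regional} contains Koll\'ar's conjecture that $\pi_1^\loc(X,x)$ is finite.

\subsection*{The inductive proof}
C.~Xu~\cite{Xu} proved Koll\'ar's conjecture and its global counterpart for profinite completions. Building on work of Tian and Xu~\cite{TianXu}, Braun proved Theorems~\ref{thm:regional} and~\ref{thm:global} together, by an induction with two steps.

The global-to-local step extracts a Koll\'ar component, whose existence rests on the minimal model program~\cite{BCHM}, and studies a neighbourhood of it by stratified Morse theory. The local-to-global step carries Takayama's method~\cite{Tak99,Tak00} over to orbifolds. It uses the orbifold Shafarevich map and Gromov's results on Poincar\'e series. The possibility of a proof without induction is raised in the introduction of~\cite{Braun}.

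\subsection*{Proofs by free curves}
Jovinelly, Lehmann and Riedl~\cite{JLR} found a short proof that the smooth locus of a klt Fano pair has finite fundamental group. They construct free curves of higher genus, using positivity theorems for the tangent sheaf and reduction to positive characteristic. Lehmann and Tanimoto~\cite{LT} extended this to weak Fano orbifolds, and Z.~Xu~\cite{ZXu} has constructed free rational curves in the smooth locus of a klt Fano variety.

These results concern projective varieties. To get from them to Theorem~\ref{thm:regional}, one still needs the global-to-local step. We know of no earlier proof of Theorem~\ref{thm:regional} that avoids this step.

\subsection*{The proof of Theorems~\ref{thm:regional} and~\ref{thm:global}}
We work on the germ itself, and no Fano variety appears in the proof of Theorem~\ref{thm:regional}. Remove from a small neighbourhood $B$ of $x$ a hypersurface $Z$ containing $X_\sing$ and $\supp\Delta$. Let $\pi\colon M\to B\setminus Z$ be the Galois cover with group $\pi_1^\reg(X,\Delta',x)$. The main step is the following estimate.

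\begin{introthm}
\label{thm:peak}
After shrinking $B$, there is a constant $C$ with the following property. For every $p\in M$ there is a holomorphic function $g$ on $M$ such that
$$
g(p)=1\qquad\text{and}\qquad \sum_{\pi(q)=y}|g(q)|^2\leq C\quad\text{for all } y\in B\setminus Z.
$$
\end{introthm}

To prove it, we first construct functions of this kind in a \emph{weighted} $L^2$-space, where the weight comes from an ample line bundle on a log resolution. The klt condition allows us to increase the weight by a factor $1+2\eps$ at no cost.

We then remove the weight. Let $\kappa$ be the Bergman kernel of the weighted space, and let $\kappa'$ be that of the subspace of functions vanishing at $p$ to order at least $\dim X/\eps$. The function $1-\kappa'/\kappa$ equals $1$ at $p$, and its integral is controlled by the codimension of the subspace. The $L^2$-estimate corrects it to a holomorphic function.

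Theorem~\ref{thm:regional} follows from Theorem~\ref{thm:peak} by Montel's theorem. For a suitable $p$ lying over a point close to $x$, the function $|g|$ is bounded away from zero on a whole fiber, and so this fiber is finite. Theorem~\ref{thm:global} follows from Theorem~\ref{thm:regional} applied to a cone.

Besides Hironaka's theorem and the $L^2$-estimate, the proof of Theorem~\ref{thm:regional} uses only classical facts about complex spaces, which we state where they are needed. No result of the papers discussed above is used, but several ideas are borrowed:
\begin{itemize}
\item Takayama~\cite{Tak99,Tak00} used the infinite dimensionality of a space of $L^2$-sections on a cover to produce weights with deep poles at little cost in positivity. This idea also drives~\cite[Part~1]{Braun}. In those works the cutoff function comes from the Shafarevich map. Here $1-\kappa'/\kappa$ takes its place.
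\item Napier and Ramachandran~\cite{NR} used the $L^2$-estimate to bound the number of sheets of a cover.
\item Estimating $\delbar$ of a quotient by the curvature of its denominator goes back to Skoda~\cite{Skoda}. The gluing in Section~\ref{sec:weighted} is the usual construction of peak sections.
\end{itemize}

\subsection*{Structure of the paper}
Part~\ref{part:functions} is devoted to Theorem~\ref{thm:peak}. Section~\ref{sec:setup} fixes the notation, and Section~\ref{sec:sums} bounds sums over fibers by $L^2$-norms. The weighted functions are constructed in Section~\ref{sec:weighted}, and the weight is removed in Section~\ref{sec:peak}. In Part~\ref{part:finite} we deduce Theorems~\ref{thm:regional} and~\ref{thm:global}.

\part{Holomorphic functions on the cover}
\label{part:functions}

\section{The cover and the $L^2$-estimate}
\label{sec:setup}

Let $x\in(X,\Delta'+\Delta'')$ be klt of dimension $n\geq1$. After passing to an affine neighbourhood, we may assume that $X$ is closed in $\CC^N$, with coordinates $z$ centered at $x$. We may also assume that there is a rational $\ell$-canonical form $\sigma$ with divisor $-\ell\Delta$, for some integer $\ell>0$. Let $Z\subset X$ be the zero set of a nonzero regular function vanishing on $\{x\}\cup X_\sing\cup\supp\Delta$. Then
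$$
\mu:=|\sigma|^{2/\ell}
$$
is a smooth volume form on $X\setminus Z$. In local coordinates it is $|F|^2\,\dif V$, where $F$ is holomorphic without zeros and $\dif V$ is Lebesgue measure. Put
$$
B_r:=X\cap\{|z|<r\},\qquad U_r:=B_r\setminus Z.
$$

By the local conic structure of analytic sets~\cite{BV}, if $r_0$ is small and $0<r\leq r_0$, then $B_r$ is connected and the inclusion $U_r\subseteq U_{r_0}$ is a homotopy equivalence. Since $X$ is normal, $U_r$ is connected too. Rescaling $z$, we may assume that $r_0=5$ and that $B_5$ computes the group
$$
\Gamma:=\pi_1^\reg(X,\Delta',x).
$$
The set $U_5$ is the complement of a proper analytic subset in the manifold $(B_5)_\sm\setminus\supp\Delta'$. Hence $\pi_1(U_5)\to\Gamma$ is surjective. Let $\pi\colon M_5\to U_5$ be the corresponding Galois cover with group $\Gamma$, and put $M_r:=\pi^{-1}(U_r)$. By the homotopy equivalence above,
\begin{equation}
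\label{eq:connected}
M_r\text{ is connected for all } 0<r\leq5.
\end{equation}
Each $U_r$ is a Stein manifold. So is $M_r$, because unramified covers of Stein manifolds are Stein~\cite{Stein}.

Functions and forms on $U_r$ and their pullbacks to $M_r$ are denoted by the same letters. For a measurable function $h\geq0$ on $M_r$ we write
$$
\pi_*h(y):=\sum_{\pi(q)=y}h(q),\qquad\text{so that}\qquad \int_{M_r}h\,\dif\mu=\int_{U_r}\pi_*h\,\dif\mu.
$$
The letters $C$ and $c$ stand for positive constants that may change from line to line. \emph{They never depend on the point $p$ under consideration.} We write $a\asymp b$ for $ca\leq b\leq Ca$. The unit disc is $\DD$, and $\DD^*:=\DD\setminus\{0\}$.

We use H\"ormander's estimate~\cite{Hor} in the following form.

\begin{theorem}
\label{thm:hormander}
Let $M$ be a Stein manifold with a volume form $\mu$ that is locally $|F|^2\,\dif V$, with $F$ holomorphic and without zeros. Let $\Omega$ be a K\"ahler form on $M$, not necessarily complete, and let $\psi\in L^1_\loc(M)$ be a plurisubharmonic (psh) function with $i\del\delbar\psi\geq\Omega$. Let $\beta$ be a smooth $\delbar$-closed $(0,1)$-form. Then there is a function $v$ with $\delbar v=\beta$ and
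$$
\int_M|v|^2e^{-\psi}\,\dif\mu\leq\int_M|\beta|^2_\Omega\, e^{-\psi}\,\dif\mu,
$$
provided that the right-hand side is finite.
\end{theorem}

This is~\cite[Cor.~5.3]{Dem} for $(n,1)$-forms with values in $K_M^{-1}$. This bundle is given the metric $e^{-\psi}\mu$, whose curvature is $i\del\delbar\psi$. Since $\beta$ is smooth, so is $v$. In particular, $v$ vanishes at every point near which $e^{-\psi}$ is not integrable.

\section{Sums over the fibers}
\label{sec:sums}

The inequality $\Delta\geq\Delta'$ enters the proof through the following lemma.

\begin{lemma}
\label{le:sums}
Let $0<r'<r\leq5$. There is a constant $C$ such that every holomorphic function $g$ on $M_r$ satisfies
$$
\sup_{U_{r'}}\pi_*|g|^2\leq C\int_{M_r}|g|^2\,\dif\mu.
$$
\end{lemma}

\begin{proof}
Otherwise there are holomorphic functions $g_1,g_2,\ldots$ with $\int_{M_r}|g_k|^2\,\dif\mu\leq2^{-k}$ and $\sup_{U_{r'}}\pi_*|g_k|^2\geq k$. We reach a contradiction by showing that $h:=\sum_k\pi_*|g_k|^2$ is bounded on $U_{r'}$.

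The set $A:=X_\sing\cup Z_\sing$ has codimension at least two in $X$. Around a point $y\in B_r\setminus A$, choose a small coordinate polydisc $u\colon V\cong\DD^n$, centered at $y$, such that $Z\cap V$ is either empty or equal to $\{u_1=0\}$. Accordingly, every connected component $\widetilde V$ of $\pi^{-1}(V\setminus Z)$ is isomorphic to $\DD^n$ or to $\DD^*\times\DD^{n-1}$, in such a way that
$$
\pi(t_1,\ldots,t_n)=(t_1^e,t_2,\ldots,t_n).
$$
The number $e$ is the same for all $\widetilde V$, since $\pi$ is Galois. By the definition of $\Gamma$, it divides $m_i$ if $\{u_1=0\}\subseteq\Delta_i$, and it is $1$ in all other cases. So the coefficient $\delta$ of $\{u_1=0\}$ in $\Delta$ satisfies $\delta\geq1-1/e$. On $\widetilde V$ we therefore have
$$
\mu\asymp|t_1|^{2(e-1-e\delta)}\,\dif V(t)\geq\dif V(t).
$$
Thus $g_k|_{\widetilde V}$ is square-integrable for Lebesgue measure, and so it extends holomorphically to $\DD^n$. The mean value inequality gives
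$$
\sup_{\frac12\DD^n}|g_k|^2\leq C\int_{\widetilde V}|g_k|^2\,\dif\mu,
$$
with $C$ independent of $k$ and $\widetilde V$. Summing over $k$ and $\widetilde V$, we find a neighbourhood $V'$ of $y$ such that the series defining $h$ converges uniformly and is bounded on $V'\setminus Z$. In particular, $h$ is psh on $U_r$.

We now use the extension theorems of Grauert and Remmert~\cite[Satz~3, Satz~4]{GR}. On a normal complex space, a psh function extends as a psh function across a nowhere dense analytic subset if it is locally bounded above along this subset, or if the subset has codimension at least two. So $h$ extends first to $B_r\setminus A$ and then to $B_r$. The extension is upper semicontinuous, hence bounded above on the compact set $\overline{B_{r'}}$.
\end{proof}

\section{Functions in a weighted $L^2$-space}
\label{sec:weighted}

The klt condition enters the proof through the following proposition.

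\begin{proposition}
\label{prop:weighted}
There are a number $0<\eps<1/2$, a constant $C$, and a smooth function $\varphi$ on $U_5$, bounded above, with the following property. For every $p\in M_4$ there is a holomorphic function $s$ on $M_4$ such that
$$
|s(p)|^2=e^{\varphi(p)}\qquad\text{and}\qquad\int_{M_4}|s|^2e^{-(1+2\eps)\varphi}\,\dif\mu\leq C.
$$
\end{proposition}

We first treat the complement of a normal crossing divisor in a polydisc. Its covers are abelian, so Fourier analysis applies.

\begin{lemma}
\label{le:fourier}
Let $\pi\colon\widetilde W\to(\DD^*)^\nu\times\DD^{n-\nu}$ be a connected cover, possibly infinite. Denote by $w$ the coordinates on the base, and let $0<\eps<1/2$. There is a constant $C$ such that for every $p\in\widetilde W$ there is a holomorphic function $g$ on $\widetilde W$ with
$$
g(p)=1\qquad\text{and}\qquad\pi_*|g|^2\leq C\,|w_1\cdots w_\nu|^{-2\eps}.
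$$
\end{lemma}

\begin{proof}
The cover is Galois, and its group $G$ is a quotient of $\ZZ^\nu$. The character group $\widehat G$ is thus a closed subgroup of $(\RR/\ZZ)^\nu$. We give it the Haar measure $\dif\alpha$ of total mass one. The set $S:=\widehat G\cap(-\eps,\eps)^\nu$ is an open neighbourhood of $0$ in $\widehat G$, so its measure $|S|$ is positive.

View $\alpha\in S$ as a real vector. Then $w^\alpha:=\exp\big(\sum_{j\leq\nu}\alpha_j\log w_j\big)$ descends from the universal cover to a holomorphic function on $\widetilde W$, on which $G$ acts through the character $\alpha$. It satisfies $|w^\alpha|\leq|w_1\cdots w_\nu|^{-\eps}$. Since $S=-S$ and $w^{-\alpha}=1/w^\alpha$, the set
$$
S_p:=\{\alpha\in S;\ |w^\alpha(p)|\geq1\}
$$
has measure at least $|S|/2$. Define
$$
g(q):=\frac1{|S_p|}\int_{S_p}\frac{w^\alpha(q)}{w^\alpha(p)}\,\dif\alpha.
$$
This function is holomorphic, and $g(p)=1$. Its values on the orbit $Gq$ are the Fourier coefficients of the function $\alpha\mapsto|S_p|^{-1}w^\alpha(q)/w^\alpha(p)$, extended by zero from $S_p$ to $\widehat G$. Parseval's identity gives
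$$
\sum_{\gamma\in G}|g(\gamma q)|^2=\frac1{|S_p|^2}\int_{S_p}\Big|\frac{w^\alpha(q)}{w^\alpha(p)}\Big|^2\dif\alpha\leq\frac2{|S|}\,|w_1(q)\cdots w_\nu(q)|^{-2\eps},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
\emph{Step 1: charts on a resolution.} By~\cite{Hir}, there is a composition $f\colon Y\to X$ of blowups with centers over $Z$ such that $Y$ is smooth and $f^{-1}(Z)$ is a simple normal crossing divisor. Such a composition is the blowup of a single ideal $(a_0,\ldots,a_J)$ whose zeros lie in $Z$~\cite[Tag~080B]{Stacks}. We identify $X\setminus Z$ with its preimage in $Y$ and put
$$
\theta:=|z|^2+\log\sum_j|a_j|^2.
$$
The form $\omega:=i\del\delbar\theta$ on $X\setminus Z$ extends to a K\"ahler form on $Y\subseteq\CC^N\times\PP^J$.

Every point of the compact set $f^{-1}(\overline{B_4})$ is the center of a small chart $w\colon W\cong\DD^n$, contained in $f^{-1}(B_5)$, in which $f^{-1}(Z)=\{w_1\cdots w_\nu=0\}$ and
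\begin{equation}
\label{eq:chart}
e^\theta\asymp\prod_{j\leq\nu}|w_j|^{2c_j},\qquad\mu\asymp\prod_{j\leq\nu}|w_j|^{2b_j}\,\dif V.
\end{equation}
Here the $c_j\geq0$ are integers. The $b_j$ are discrepancies of $(X,\Delta)$, so $b_j>-1$. Fix finitely many such charts whose subsets $\{|w|<1/4\}$ cover $f^{-1}(\overline{B_4})$. In each of them, fix a smooth function $0\leq\chi\leq1$ with compact support that equals $1$ on $\{|w|\leq1/2\}$.

\emph{Step 2: the choice of $\varphi$ and $\eps$.} For $p\in M_4$, pick one of these charts $W$ with $\pi(p)\in\{|w|<1/4\}$, and define
$$
\lambda_p:=n\chi\log|w-w(p)|^2,
$$
extended by zero to $Y$. This function is psh on $\{|w|<1/2\}$. On $\{|w|\geq1/3\}$ it is bounded in the $C^2$-norm, uniformly in $p$. So $\lambda_p\leq C$, and there is an integer $m\geq1$, independent of $p$, such that $i\del\delbar\lambda_p\geq-(m-1)\omega$.

Set $\varphi:=m\theta$. Since all $b_j>-1$, we can choose $0<\eps<1/2$ so small that in all our charts
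\begin{equation}
\label{eq:eps}
b_j-2\eps mc_j-\eps>-1\qquad\text{for all } j\leq\nu.
\end{equation}

\emph{Step 3: gluing.} Let $\widetilde W\subseteq M_5$ be the connected component of $\pi^{-1}(W\setminus f^{-1}(Z))$ that contains $p$, and let $g$ be the function given by Lemma~\ref{le:fourier}. The constant of that lemma can be taken independent of $p$, because there are finitely many charts and the components over one chart are isomorphic covers. Put $s_0:=g\prod_{j\leq\nu}w_j^{mc_j}$. By~\eqref{eq:chart} and~\eqref{eq:eps}, we have $|s_0(p)|^2\asymp e^{\varphi(p)}$ and
\begin{equation}
\label{eq:s0}
\int_{\widetilde W}|s_0|^2e^{-(1+2\eps)\varphi}\,\dif\mu\leq C\int_{\DD^n}\prod_{j\leq\nu}|w_j|^{2(b_j-2\eps mc_j-\eps)}\,\dif V\leq C.
\end{equation}

Extend $\chi s_0$ by zero to a smooth function on $M_5$. We apply Theorem~\ref{thm:hormander} on $M_4$ with
$$
\Omega=\omega,\qquad\psi=(1+2\eps)\varphi+\lambda_p,\qquad\beta=\delbar(\chi s_0)=s_0\,\delbar\chi.
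$$
The choice of $m$ ensures that $i\del\delbar\psi\geq\omega$. Since $\delbar\chi$ is supported in $\{|w|\geq1/2\}$, we have $|\delbar\chi|_\omega^2\,e^{-\lambda_p}\leq C$. By~\eqref{eq:s0}, we obtain a function $v$ with $\delbar v=\beta$ and $\int_{M_4}|v|^2e^{-\psi}\,\dif\mu\leq C$.

Near $p$, the function $e^{-\lambda_p}=|w-w(p)|^{-2n}$ is not integrable, so $v(p)=0$. Hence $s:=\chi s_0-v$ is holomorphic and $|s(p)|^2\asymp e^{\varphi(p)}$. The required integral bound follows from~\eqref{eq:s0}, the estimate for $v$, and $\lambda_p\leq C$. It remains to multiply $s$ by a bounded constant.
\end{proof}

\section{Proof of Theorem~\ref{thm:peak}}
\label{sec:peak}

Take $\varphi$ and $\eps$ as in Proposition~\ref{prop:weighted}. Let $\HH$ be the Hilbert space of holomorphic functions $s$ on $M_4$ with
$$
\|s\|^2:=\int_{M_4}|s|^2e^{-(1+2\eps)\varphi}\,\dif\mu<\infty.
$$
It is nonzero and stable under multiplication by polynomials in $z$. So it is infinite dimensional.

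Recall that the \emph{Bergman kernel} of a nonzero closed subspace of $\HH$ is the function $\sum_j|s_j|^2$, where $(s_j)$ is an orthonormal basis of the subspace. It is smooth, its logarithm is psh, and its value at $q$ is the supremum of $|s(q)|^2$ over the unit vectors $s$ of the subspace. The Bergman kernel $\kappa$ of $\HH$ itself satisfies
\begin{equation}
\label{eq:kappa}
\kappa\geq c\,e^\varphi\ \text{ on } M_4,\qquad\kappa\leq C\ \text{ on } M_3.
\end{equation}
The first inequality is Proposition~\ref{prop:weighted}. The second follows from Lemma~\ref{le:sums}, since $\varphi$ is bounded above.

\begin{proposition}
\label{prop:unweighted}
There is a constant $C$ such that for every $p\in M_4$ there is a holomorphic function $g$ on $M_4$ with
$$
g(p)=1\qquad\text{and}\qquad\int_{M_4}|g|^2\kappa^{-2\eps}\,\dif\mu\leq C.
$$
\end{proposition}

\begin{proof}
\emph{Step 1: the cutoff function.} Fix an integer $k\geq n/\eps$. Let $\HH'\subseteq\HH$ be the closed subspace of functions vanishing to order at least $k$ at $p$. Its codimension $d$ is at most $\binom{n+k-1}{n}$, so $\HH'\neq0$. Let $\kappa'$ be its Bergman kernel, and let $s_1,\ldots,s_d$ be an orthonormal basis of its orthogonal complement. Then $\kappa=\kappa'+\kappa''$ with $\kappa'':=\sum_{j\leq d}|s_j|^2$. The function
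$$
\rho:=\frac{\kappa''}{\kappa}=1-\frac{\kappa'}{\kappa}
$$
is smooth, takes values in $[0,1]$, and satisfies $\rho(p)=1$. By the first inequality in~\eqref{eq:kappa},
\begin{equation}
\label{eq:mass}
\int_{M_4}\rho\,\kappa^{-2\eps}\,\dif\mu=\sum_{j\leq d}\int_{M_4}\frac{|s_j|^2}{\kappa^{1+2\eps}}\,\dif\mu\leq C\sum_{j\leq d}\|s_j\|^2\leq C\binom{n+k-1}{n}.
\end{equation}
This bound does not depend on $p$.

\emph{Step 2: its derivative.} We claim that
\begin{equation}
\label{eq:gradient}
i\del\rho\wedge\delbar\rho\leq\rho(1-\rho)\,i\del\delbar\log\kappa.
\end{equation}
Where $\rho$ equals $0$ or $1$, it has an extremum, and both sides vanish. Elsewhere, put $\tau:=\log\kappa''-\log\kappa'$. Then $\rho=e^\tau/(1+e^\tau)$ and $\log\kappa=\log\kappa'+\log(1+e^\tau)$. Differentiating, we get $\del\rho=\rho(1-\rho)\,\del\tau$ and
$$
i\del\delbar\log\kappa=(1-\rho)\,i\del\delbar\log\kappa'+\rho\,i\del\delbar\log\kappa''+\rho(1-\rho)\,i\del\tau\wedge\delbar\tau.
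$$
The first two terms on the right are semipositive, and~\eqref{eq:gradient} follows.

\emph{Step 3: the correction.} Put
$$
\psi:=\eps\log\kappa+\eps\log\kappa'+|z|^2,\qquad\Omega:=i\del\delbar\big(\eps\log\kappa+|z|^2\big).
$$
Then $\Omega$ is a K\"ahler form on $M_4$, and $i\del\delbar\psi\geq\Omega$. From $\kappa'=(1-\rho)\kappa$ and from~\eqref{eq:gradient} we get
$$
e^{-\psi}=(1-\rho)^{-\eps}\kappa^{-2\eps}e^{-|z|^2},\qquad|\delbar\rho|^2_\Omega\leq\frac{\rho(1-\rho)}{\eps}.
$$
As $\eps<1$, it follows that $|\delbar\rho|^2_\Omega\,e^{-\psi}\leq\eps^{-1}\rho\,\kappa^{-2\eps}$ almost everywhere. By~\eqref{eq:mass} and Theorem~\ref{thm:hormander}, there is a smooth function $v$ with
$$
\delbar v=\delbar\rho,\qquad\int_{M_4}|v|^2e^{-\psi}\,\dif\mu\leq C.
$$

Let $u$ be local coordinates centered at $p$. The unit vectors of $\HH'$ are uniformly bounded near $p$, so the Schwarz lemma gives $\kappa'=O(|u|^{2k})$. Since $k\eps\geq n$, the function $e^{-\psi}$ is not integrable near $p$, and hence $v(p)=0$.

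Thus $g:=\rho-v$ is holomorphic and $g(p)=1$. Finally, $\rho^2\leq\rho$ and $\kappa^{-2\eps}\leq e^{16}e^{-\psi}$ on $M_4$, so
$$
\int_{M_4}|g|^2\kappa^{-2\eps}\,\dif\mu\leq2\int_{M_4}\rho\,\kappa^{-2\eps}\,\dif\mu+2e^{16}\int_{M_4}|v|^2e^{-\psi}\,\dif\mu.
$$
Both terms on the right are bounded independently of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peak}]
We take $B=B_2$ and $M=M_2$. For $p\in M_2$, let $g$ be as in Proposition~\ref{prop:unweighted}. The second inequality in~\eqref{eq:kappa} gives $\int_{M_3}|g|^2\,\dif\mu\leq C$. Then Lemma~\ref{le:sums} gives $\pi_*|g|^2\leq C$ on $U_2$.
\end{proof}

\part{Finiteness}
\label{part:finite}

\section{The regional fundamental group}

A holomorphic function on a finite cover has a characteristic polynomial whose coefficients are functions on the base. We use the corresponding infinite product.

\begin{proof}[Proof of Theorem~\ref{thm:regional}]
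We keep the notation of Section~\ref{sec:setup}. Since $\pi_1^\reg(X,x)$ is a quotient of $\Gamma$, it suffices to show that $\Gamma$ is finite.

Choose points $p_j\in M_2$ with $\pi(p_j)\to x$. Theorem~\ref{thm:peak} gives a constant $C$ and holomorphic functions $g_j$ on $M_2$ with $g_j(p_j)=1$ and $\pi_*|g_j|^2\leq C$. For $(y,t)\in U_2\times\CC$, define
$$
P_j(y,t):=\prod_{\pi(q)=y}\big(1-t\,g_j(q)^2\big).
$$
The product converges absolutely, so it does not depend on the order of the factors. Locally on $U_2$, its partial products are holomorphic and bounded by $e^{C|t|}$. Hence $P_j$ is holomorphic, and
$$
|P_j(y,t)|\leq e^{C|t|},\qquad P_j(y,0)=1.
$$
By Riemann's extension theorem on the normal space $B_2\times\CC$, each $P_j$ extends holomorphically to this space, with the same two properties. Montel's theorem holds on reduced complex spaces~\cite[Ch.~V]{GunRos}. So after passing to a subsequence, the $P_j$ converge locally uniformly on $B_2\times\CC$ to a holomorphic function $P$.

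The entire function $P(x,\cdot)$ takes the value $1$ at the origin, so its zeros are isolated. Choose $R>1$ such that it has no zero on the circle $|t|=R$. By continuity and locally uniform convergence, there is $0<r<2$ such that for all large $j$,
$$
P_j(y,t)\neq0\qquad\text{whenever } y\in B_r\text{ and }|t|=R.
$$
Fix such a $j$, large enough that $p_j\in M_r$. No factor of $P_j$ vanishes at these points $(y,t)$, so $|g_j|^2$ does not take the value $1/R$ on $M_r$. But $|g_j(p_j)|^2=1>1/R$, and $M_r$ is connected by~\eqref{eq:connected}. Therefore $|g_j|^2>1/R$ on all of $M_r$. Summing over one fiber gives $|\Gamma|\leq CR$.
\end{proof}

\section{Weakly Fano pairs}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Write $D=D'+D''$. We may assume that $\dim Y\geq1$. By Kodaira's lemma, $-(K_Y+D)\sim_\QQ H+E$ with $H$ ample and $E\geq0$. For small rational $\eta>0$, the pair $(Y,D+\eta E)$ is klt, and
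$$
-(K_Y+D+\eta E)\sim_\QQ-(1-\eta)(K_Y+D)+\eta H
$$
is ample. Adding $\eta E$ to $D''$ does not change $\pi_1(Y_\sm,D')$. So we may assume that $L:=-\ell(K_Y+D)$ is an ample Cartier divisor for some integer $\ell>0$.

Consider the normal affine cone
$$
X:=\Spec\bigoplus_{k\geq0}H^0(Y,kL),
$$
with vertex $x$, and the $\CC^*$-bundle $\phi\colon X\setminus x\to Y$. Let $\Delta'$ and $\Delta''$ be the closures of $\phi^*D'$ and $\phi^*D''$. The cone over a klt pair $(Y,D)$, taken with respect to an ample Cartier divisor that is a positive multiple of $-(K_Y+D)$, is klt~\cite[Le.~3.1]{Kol}. By Theorem~\ref{thm:regional}, the group $\pi_1^\reg(X,\Delta',x)$ is finite.

Embed $X$ by homogeneous generators of positive degree, and let $B$ be its intersection with a small ball around $x$. Then $\phi\colon B\setminus x\to Y$ is a fiber bundle whose fibers are punctured discs. As they are connected, we get a surjection
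$$
\pi_1\big(B_\sm\setminus(\supp\Delta'\cup\{x\})\big)\longrightarrow\pi_1(Y_\sm\setminus\supp D').
$$
The group on the left equals $\pi_1(B_\sm\setminus\supp\Delta')$, since $\dim X\geq2$. A small loop around a component of $\Delta'$ is mapped to a small loop around the corresponding component of $D'$, which has the same coefficient. So the surjection descends to a surjection $\pi_1^\reg(X,\Delta',x)\to\pi_1(Y_\sm,D')$, and the latter group is finite.
\end{proof}

\end{document}
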